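\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[An exact criterion for random partial sums]{Adapted trigonometric chaos and an exact criterion for the behaviors of random partial sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which asymptotic behaviors of the partial sums of a random series $\sum n^{-1/2}\xi_ne^{int}$ occur at some point of the circle. A behavior is any Borel property of a sequence which is unaffected by adding a convergent sequence. It occurs if and only if it carries a measure whose densities $M_N$ with respect to the Gaussian law satisfy $\sum N^{-2}\E M_N^2<\infty$. Otherwise it is covered by a family of events with summable first moments. No critical case is left undecided, and the same criterion tells which Riesz capacities of the exceptional set vanish. It follows that the series has exactly the behaviors of a branching random walk. The proof uses multiplicative chaos with adapted coefficients.
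\end{abstract}

{\small\textbf{Keywords--} Random Fourier series, Multiplicative chaos, Exceptional points, Capacity, Branching random walk}

{\small\textbf{MSC(2020)--} 42A61, 60G57, 60G17, 60J80, 28A78}

\tableofcontents

\section{Introduction}

Let $\xi_1,\xi_2,\dots$ be independent complex random variables such that
\begin{equation}\label{hyp}
\E\xi_n=0,\qquad \E|\xi_n|^2=1,\qquad \sup_n\E e^{c|\xi_n|^2}<\infty\ \text{ for some }c>0 .
\end{equation}
We are interested in the partial sums
\begin{equation}\label{series}
S_N(t)=\sum_{n=1}^N\frac{\xi_n}{\sqrt n}\,e^{int},\qquad t\in\T=\mathbb R/2\pi\mathbb Z .
\end{equation}
We suppose either that $\E\xi_n^2=0$ for all $n$, or that all $\xi_n$ are real. In the second case, which includes random signs, the points $0$ and $\pi$ are removed from the circle.

If $\xi_n=e^{i\omega_n}$ with uniform phases, the real part of (\ref{series}) is the principal series studied by Fan and Meyer \cite{FM}. At a fixed point it moves like a Brownian motion at time $\frac12\log N$. With their trigonometric chaos, Fan and Meyer found exceptional points where $\re S_N(t)/\log N\to\alpha/2$, for each $|\alpha|<2$, and points with many other speeds of divergence. The question behind this work is to describe \emph{everything} that the partial sums can do. We answer it up to convergent errors.

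A \emph{behavior} is a Borel set $\Gamma\subset\CC^{\mathbb N}$ such that $x+h\in\Gamma$ whenever $x\in\Gamma$ and $h$ is a convergent sequence. Put
$$
S(t)=(S_N(t))_{N\ge1},\qquad E_\Gamma=\{t:\ S(t)\in\Gamma\}.
$$
Let $\gamma$ be the law of $(\sum_{n\le N}z_n/\sqrt n)_{N\geq 1}$, where the $z_n$ are independent standard complex Gaussians. For $\beta>0$, call a set $\Gamma$ \emph{$\beta$-negligible} if there are Borel sets $A_N$, depending only on $x_1,\dots,x_N$, such that
\begin{equation}\label{negl}
\Gamma\subset\limsup_{N\to\infty}A_N,\qquad \sum_NN^\beta\gamma(A_N)<\infty .
\end{equation}
For $0\le s<1$, we write $\capa_sE>0$ if $E$ carries a probability measure $\mu$ of finite energy $\iint|t-t'|^{-s}d\mu\,d\mu$. Thus $\capa_0E>0$ just means $E\ne\emptyset$.

Here is our main result. Its proof is completed in \S\ref{sec:univ}.

\begin{thm}\label{main}
Let $\Gamma$ be a behavior and $0<\beta\le1$. The following are equivalent.
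\begin{itemize}
\item[(a)] Almost surely $\capa_{1-\beta}E_\Gamma>0$.
\item[(b)] $\Gamma$ is not $\beta$-negligible.
\item[(c)] $\Gamma$ carries a probability measure whose marginals on $(x_1,\dots,x_N)$ have densities $M_N$ with respect to those of $\gamma$, and
$$
\sum_{N=1}^\infty\frac1{N^{1+\beta}}\int M_N^2\,d\gamma<\infty .
$$
\end{itemize}
If they fail, then almost surely $\capa_{1-\beta}E_\Gamma=0$.
\end{thm}

The case $\beta=1$ decides whether $E_\Gamma$ is empty. When it is not, the theorem gives
$$
\dim E_\Gamma=1-\inf\{\beta>0:\ \Gamma\text{ is not $\beta$-negligible}\}\qquad\text{a.s.}
$$

Condition (b) says that the first moment method cannot exclude $\Gamma$. Condition (c) is a second moment condition, of the same form as Shepp's condition for non-covering by random arcs \cite{Sh}. For general sets they differ, as Hausdorff measure and capacity do. For example,
$$
\{x:\ \re(x_{2^k}-x_{2^{k-1}})\ge0\ \text{ for all }k\ge1\}
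$$
satisfies (b) but not (c) with $\beta=1$. The main point of the proof is that invariance under convergent sequences closes this gap.

Since both moment methods are sharp, results can be moved between models. Take the binary tree, and attach to each vertex of depth $k\ge0$ an independent copy of the block $(z_n)_{2^{k-1}<n\le2^k}$. Each ray then carries a sequence of partial sums with law $\gamma$.

\begin{thm}\label{tree}
For every behavior $\Gamma$, almost surely, $E_\Gamma\ne\emptyset$ if and only if some ray of the tree carries a sequence in $\Gamma$.
\end{thm}

The next statement shows the precision of this transfer. It concerns the endpoint $\alpha=2$, which is not covered in \cite{FM}.

\begin{cor}\label{edge}
{\rm(1)} Almost surely
$$
\inf_t\ \limsup_{N\to\infty}\frac{\log N-\re S_N(t)}{(\log N)^{1/3}}=\frac34(6\pi^2)^{1/3}.
$$
{\rm(2)} Let $f$ increase to infinity. Almost surely, there is a point $t$ with
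$$
\limsup_{k\to\infty}\big(\re S_{2^k}(t)-k\log2+\tfrac14\log k-f(k)\big)\ge0
$$
if and only if $\sum k^{-1}e^{-2f(k)}=\infty$.
\end{cor}

By summation by parts, Theorem \ref{main} also applies to $\sum\rho_n\xi_ne^{int}$ whenever $\sqrt n\rho_n$ is positive and monotone (cf. Corollary \ref{coef}). This includes all the coefficients $n^{-r}$.

\medskip

Earlier results on (\ref{series}) concern particular behaviors. Dvoretzky and Erd\H os \cite{DE} proved divergence everywhere for random signs. Michelen and Sawhney \cite{MS} found points of convergence when the coefficients are $o(n^{-1/2})$, and noted that (\ref{series}) has points of boundedness. The chaos measures carried by points of logarithmic growth are constructed in \cite{Ju,FM}, within the theory of Kahane \cite{Ka}, and are compared with Gaussian chaos in \cite{KK,BG}. For critical measures, see \cite{Gu}.

More is known on trees. Attia and Barral \cite{AB} describe the behaviors of linear order of a branching random walk. Capacity conditions like (c), for general sets of paths, go back to Evans \cite{Ev} and Lyons \cite{Ly}. Their necessity on a tree comes from a Markov property, which a trigonometric series does not have. We prove instead that (b) implies (c), and to our knowledge this is new for trees too. Theorem \ref{tree} is in the spirit of the intersection equivalence of Peres \cite{Pe}. The tree versions of Corollary \ref{edge} are theorems of Jaffuel \cite{Ja} and Hu \cite{Hu}.

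\medskip

In \S2 we realize the Gaussian series on Wiener space and collect the known results we need. In \S3 we show that a drift can be made regular at the price of a convergent perturbation, and that every irregularity removed lowers its cost. A regular drift defines a chaos bounded in $L^2$, which is built in \S4. Negligible behaviors are excluded in \S5. The Gaussian assumption is removed in \S6, and \S7 contains the applications.

\medskip
{\bf Notation.} The letters $C,c$ denote positive constants which may change from line to line. We write $u\asymp v$ if $cv\le u\le Cv$. For complex numbers, $z\cdot z'=\re(\bar zz')$. The distance on $\T$ is $|t-t'|$. We fix $\beta\in(0,1]$ and put $\kappa=2\beta$.

\section{Wiener space and the Gaussian series}

\subsection{Rotations of Brownian motion}
Put $v_N=\frac12\sum_{n\le N}1/n$, and let $\lambda(v)=n$ for $v_{n-1}<v\le v_n$. Then $\lambda(v)\asymp e^{2v}$. Let $\W$ be the law of standard planar Brownian motion on the space of continuous paths $x:[0,\infty)\to\CC$ with $x(0)=0$, and let $(\F_v)$ be the natural filtration. The maps
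$$
(\theta_tx)(v)=\int_0^ve^{i\lambda(u)t}\,dx(u)\qquad(t\in\T)
$$
are given by finite sums. They form a group which preserves $\W$ and each $\F_v$. If $W$ has law $\W$, the variables $\xi_n=\sqrt n\,(W(v_n)-W(v_{n-1}))$ are standard complex Gaussians, and
$$
S_N(t)=(\theta_tW)(v_N).
$$
We call this the \emph{Gaussian series}. For a path $x$, we write $x\in\Gamma$ if $(x(v_N))_N\in\Gamma$.

Let $[x]_{a,j}$ be the H\"older seminorm of exponent $a$ of $x$ on $[j-1,j]$. We measure the recent oscillation of a path by
$$
u_j(x)=1+[x]_{3/8,j},\qquad R_k(x)=\max_{1\le j\le k}e^{-(k-j)/180}\,u_j(x).
$$
Under $\W$ the $u_j$ are i.i.d., and they have Gaussian tails by Fernique's theorem.

\subsection{Known results}
We use the following facts.
\begin{itemize}
\item[(K1)] (Girsanov, F\"ollmer; see \cite{Fo}, \cite[Ch.~VIII]{RY}.) Let $\nu$ be a probability measure with a density $M_v$ with respect to $\W$ on every $\F_v$. Under $\nu$ we have $x=B+\int_0^\cdot b$, where $B$ is a planar Brownian motion for the filtration, $b$ is progressively measurable and locally square integrable, and
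$$\log M_v=\int_0^vb\cdot dB+\frac12\int_0^v|b|^2 .$$
\item[(K2)] (Ciesielski \cite{Ci}.) Let $g_{j,n}(x)$, $n\ge1$, be the integrals against $dx$ of the normalized Haar functions of mean zero on $[j-1,j]$. For $0<a<1$,
$$
[x]_{a,j}\asymp|x(j)-x(j-1)|+\sup_n n^{a-1/2}|g_{j,n}(x)|,
$$
and any coefficients for which the right side is finite come from a path. Under $\W$, the real and imaginary parts of the $g_{j,n}$ are independent standard normal variables, independent of $(x(j))_{j\ge1}$.
\item[(K3)] (Frostman; see \cite[Ch.~II]{Ca}.) If an analytic subset of $[0,1]$ has positive Hausdorff measure for a continuous increasing gauge $h$, it carries a probability measure which gives mass at most $Ch(|I|)$ to every interval $I$.
\item[(K4)] (Jankov, von Neumann; see \cite[\S18]{Ke}.) The projection of a Borel subset of a product of Polish spaces is universally measurable, and the set has a universally measurable section over it.
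\item[(K5)] (Lyons \cite{Ly}; see also \cite{Pe}.) For $0<s<1$ there is a random compact set $F_s\subset\T$, a fractal percolation, which meets a compact set $E$ with positive probability if and only if $\capa_sE>0$.
\end{itemize}

By (K4) and inner regularity, (K5) extends to Borel sets $E$. By (K4) again, the event $\{\capa_sE_\Gamma>0\}$ is measurable. Changing finitely many $\xi_n$ does not change $E_\Gamma$, so \emph{this event has probability $0$ or $1$}.

\subsection{A Frostman measure on $\Gamma$}

\begin{lem}\label{frost}
If a behavior $\Gamma$ is not $\beta$-negligible, there is a probability measure on paths, carried by $\Gamma$, whose densities on $\F_k$ satisfy $M_k\le Ce^{\kappa k}$.
\end{lem}

\begin{proof}
Write $z_n=\sqrt n(x_n-x_{n-1})$. Cut $\CC$ into $q_n\ge4$ cells of equal Gaussian measure, so that each cell meeting $\{|z|\le n\}$ has diameter at most $1/n$. Let $d_n\in\{0,\dots,q_n-1\}$ be the number of the cell containing $z_n$. Put $r_N=(q_1\cdots q_N)^{-1}$ and $\pi(x)=\sum d_nr_n$. Let $h$ be the increasing piecewise linear function with $h(r_N)=N^\beta r_N$.

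The set $\limsup\{|z_N|>N\}$ is $\beta$-negligible. Hence its complement $\Gamma_0$ in $\Gamma$ is not. Let $I$ be an interval with $r_N\le|I|<r_{N-1}$, $N\ge2$. Then $\pi^{-1}(I)$ lies in a set $A$ depending on $N$ coordinates, with
$$N^\beta\gamma(A)\le3N^\beta|I|\le6h(|I|).$$
If $\pi(\Gamma_0)$ had zero $h$-measure, it would be covered infinitely often by intervals with $\sum h(|I|)<\infty$, and $\Gamma_0$ would be negligible. So (K3) applies to $\pi(\Gamma_0)$.

Choose a point with the resulting non-atomic law and read its digits $d_n$. Then choose the $z_n$ independently, with the Gaussian law conditioned on the cells $d_n$. The sequence obtained differs from an element of $\Gamma_0$ by the partial sums of a series with terms $O(n^{-3/2})$, so it lies in $\Gamma$. The density of its first $N$ terms is at most $CN^\beta$. Finally, join its values by independent Brownian bridges on the intervals $[v_{N-1},v_N]$.
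\end{proof}

\section{Regularization of drifts}

In this section $\Gamma$ is a behavior, and $\ell$ is a Lipschitz function with
\begin{equation}\label{gauge}
\ell(0)=0,\qquad \kappa\le\ell'\le1.02\,\kappa .
\end{equation}
We are given a probability measure $\nu$ on paths, carried by $\Gamma$, whose densities satisfy, for some $q\ge1$,
\begin{equation}\label{weak}
M_k\le Ce^{\ell(k)}R_k^{\,q}\qquad(k\ge1).
\end{equation}
The factor $R_k^q$ and the freedom in $\ell$ will be needed in \S5. Probabilities and expectations refer to $\nu$, and $B,b$ are as in (K1).

Call a process $m$ \emph{admissible} if it is adapted and locally absolutely continuous, with $m_0=0$ and $\dot m$ locally square integrable. We attach to it
\begin{align*}
y_v&=B_v+\int_0^vm, &Z_v&=\exp\Big(\int_0^vm\cdot dB+\frac12\int_0^v|m|^2\Big),\\
L_v&=\log Z_v-\ell(v), &U_v&=1+\sup_{[0,v]}|m|+\int_0^v|\dot m|^2 .
\end{align*}

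\begin{thm}\label{reg}
There are a constant $A$ and an admissible process $m$, bounded by a deterministic constant on each bounded interval, such that the event
$$
\Omega_1=\Big\{y\in\Gamma,\quad\sum_{k\ge0}e^{L_k}U_k^6\le A\Big\}
$$
has positive probability.
\end{thm}

\subsection{Construction of the new drift}
We truncate $b$ and then average it. Both operations are made milder as the cost $G$ that they have already saved grows.

\begin{lem}\label{filter}
There is an admissible $m$ such that $\nu(y\in\Gamma)>0$ and, for every $p>0$,
\begin{equation}\label{gain}
\sup_{k\ge1}\big(L_k+p\log U_k-q\log R_k(B)\big)<\infty\qquad\text{a.s.}
\end{equation}
\end{lem}

\begin{proof}
Solve, path by path, the system
$$
\dot m=G^3(\hat b-m),\qquad \dot G=G^2|f|+|b-m|^2,\qquad m_0=0,\quad G_0=1,
$$
where $\hat b$ is the projection of $b$ on the disc of radius $G^2$ centered at $0$, and $f=b-\hat b$. The right side is locally Lipschitz in $(m,G)$ with a locally integrable constant. So there is a unique maximal solution, and it is adapted. As $m$ is an average of $0$ and of past values of $\hat b$, we have $|m|\le G^2$. Consequently $|\hat b-m|\le|b-m|$, and
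\begin{equation}\label{UG}
\int_0^v|b-m|^2\le G_v,\qquad\int_0^v|\dot m|^2\le G_v^7,\qquad U_v\le3G_v^7 .
\end{equation}

Since $\hat b\cdot f=G^2|f|$, we have
$$
|b|^2-|m|^2=2G^2|f|+|f|^2+|\hat b-m|^2+G^{-3}\frac d{dv}|m|^2 .
$$
The last term has a non-negative integral over $[0,v]$, as one sees by integrating by parts. Also $|f|^2+|\hat b-m|^2\ge\frac12|b-m|^2$. Therefore
$$
\int_0^v(|b|^2-|m|^2)\ge\tfrac12(G_v-1).
$$
In particular the solution does not explode.

The process $-\int_0^v(b-m)\cdot dB-\frac18\int_0^v|b-m|^2$ is a.s. bounded above, being four times the logarithm of a positive local martingale. With (K1) and (\ref{UG}) we get
$$
\sup_v\big(\log Z_v-\log M_v+\tfrac18G_v\big)<\infty\qquad\text{a.s.}
$$
For $j\le k$, the norm of $b$ in $L^2[j-1,j]$ is at most $2G_k^2$. Hence
\begin{equation}\label{RR}
R_k(x)\le3G_k^2R_k(B).
\end{equation}
Together with (\ref{weak}) and (\ref{UG}), this proves (\ref{gain}).

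It remains to compare $y$ with $x\in\Gamma$. We have
$$
x(v)-y_v=\int_0^vf+\int_0^vG^{-3}\,dm=\int_0^vf+3\int_0^vmG^{-4}\,dG+\frac{m_v}{G_v^3}.
$$
The two integrals on the right converge absolutely as $v\to\infty$, since both are dominated by $\int G^{-2}dG$. The last term has modulus at most $1/G_v$. So $y\in\Gamma$ on the event $\{G_\infty=\infty\}$, and we are done if this event has positive probability.

Suppose instead that $G_\infty<\infty$ a.s. Then $m$ is bounded, and $\dot m$ and $b-m$ belong to $L^2(0,\infty)$. Define $g$ by $\dot g=b-m-g$, $g_0=0$. Then $g,\dot g\in L^2$, so $g\to0$. We replace $m$ by $\tilde m=m+g$. The new $U$ is bounded. Since $b-\tilde m=\dot g$, the new $y$ is $x-g$, which lies in $\Gamma$. The new $Z$ satisfies
$$
\log M_v-\log Z_v=\int_0^v\dot g\cdot dB+\frac12\int_0^v|\dot g|^2+\tilde m_v\cdot g_v-\int_0^v g\cdot d\tilde m ,
$$
which is a.s. bounded. Thus (\ref{gain}) follows again from (\ref{weak}) and (\ref{RR}).
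\end{proof}

\subsection{Time spent near the maximum}
Fix $m$ as in Lemma \ref{filter}. For $n\ge1$ put
$$
\Lambda_v=L_v+12\log U_v,\qquad T_n=\inf\{v:\Lambda_v\ge n\}.
$$
The process $1/Z$ is a positive local martingale. By the maximal inequality and (\ref{gauge}), for every stopping time $T$,
\begin{equation}\label{persist}
\nu\big(L\ge L_T-3\text{ on }[T,T+1]\ \big|\ \F_T\big)\ge\tfrac12\qquad\text{on }\{T<\infty\}.
\end{equation}

The next lemma turns a bound on a supremum into a bound on a sum. When $|m|$ is small, $L$ drifts down. When $|m|$ is large, $L$ fluctuates too much to stay just below a given level. Fast switching between these regimes increases $U$.

\begin{lem}\label{occ}
There is a constant $C$, independent of $n$, such that
$$
\E\sum_{0\le k<T_n}e^{(L_k-n)/2}\le C .
$$
\end{lem}

\begin{proof}
Take smooth functions $\psi_1,\psi_2\ge0$ on $\CC$ with $\psi_1+\psi_2=1$, supported in $\{|z|^2\ge1.4\kappa\}$ and $\{|z|^2\le1.5\kappa\}$ respectively. Let $(\psi,a)$ be $(\psi_1,\frac12)$ or $(\psi_2,\frac14)$. By It\^o's formula, $Y=\psi(m)^2e^{a(L-n)}$ is a local martingale plus the integral of
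$$
D=a\Big(\frac{1+a}2|m|^2-\ell'\Big)Y+2e^{a(L-n)}\psi(m)\,\nabla\psi(m)\cdot\dot m .
$$
On the support of $\psi$, the bracket is at least $0.03\kappa$ in the first case, and at most $-\kappa/16$ in the second. With the corresponding sign, Young's inequality gives
$$
\pm D\ge cY-Ce^{a(L-n)}|\dot m|^2 .
$$
Before time $T_n$ we have $e^{a(L-n)}\le U^{-3}$. Hence $0\le Y\le1$ there, and $\int_0^{T_n}e^{a(L-n)}|\dot m|^2\le1$. Taking expectations along a localizing sequence, we obtain $\E\int_0^{T_n}Y\le C$ in both cases. Since $\psi_1^2+\psi_2^2\ge\frac12$ and $L\le n$ before $T_n$,
$$
\E\int_0^{T_n}e^{(L_v-n)/2}\,dv\le C .
$$

By (\ref{persist}), the expectation in the lemma is at most twice that of the sum restricted to those $k$ for which $L\ge L_k-3$ on $[k,k+1]$. In the restricted sum, the terms with $k+1\le T_n$ add up to at most $e^{3/2}\int_0^{T_n}e^{(L-n)/2}$. There is at most one other term, and it is at most $1$.
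\end{proof}

\subsection{Removal of the oscillation factor}

\begin{lem}\label{bdd}
Almost surely $\sup_v\Lambda_v<\infty$.
\end{lem}

\begin{proof}
Suppose that the supremum is infinite with probability $p_0>0$. Use (\ref{persist}) at $T_n$, and (\ref{gain}) with $p=12+4q$. We find $c>0$ such that, for every $n$, the following holds with probability at least $p_0/4$: the time $T_n$ is finite, and for $k=\lceil T_n\rceil$,
$$
\Lambda_k\ge n-3,\qquad R_k(B)\ge c\,e^{n/q}\,U_k^4 .
$$
Work on this event, with $n$ large. Let $j\le k$ attain the maximum defining $R_k(B)$, and put $u=u_j(B)$. Then
$$
u\ge ce^{n/q},\qquad U_k\le u^{1/4},\qquad k-j\le180\log u,
$$
and $u_i(B)\le u$ for $j\le i\le k$. For these $i$, integration by parts gives $|\int_{i-1}^im\cdot dB|\le2U_ku$. It follows that
$$
n-L_{j-1}\le3+12\log U_k+(k-j+1)(2U_ku+U_k^2)\le u^{3/2}.
$$
Moreover $j-1<T_n$. So on our event
$$
1\le\sum_{j\ge1}1_{\{j-1<T_n\}}\,e^{(L_{j-1}-n)/2}\ e^{u_j(B)^{3/2}}\,1_{\{u_j(B)\ge ce^{n/q}\}} .
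$$
Now $u_j(B)$ is independent of $\F_{j-1}$. Lemma \ref{occ} yields
$$
p_0/4\le C\,\E\big[e^{u_1(B)^{3/2}};\ u_1(B)\ge ce^{n/q}\big].
$$
The right side tends to $0$ as $n\to\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Almost surely $T_n=\infty$ for some $n$. Then $e^{L_k}U_k^6\le e^{n/2}e^{L_k/2}$, and the series converges by Lemma \ref{occ}. So $\Omega_1$ has positive probability when $A$ is large. Choose a continuous function $\varphi$ such that $|m|<\varphi$ at all times on a part of $\Omega_1$ of positive probability. Stop $m$ when $|m|$ first reaches $\varphi$.
\end{proof}

\subsection{The regularized measure}\label{sec:star}
Let $\nu^*$ be the law of $y$ conditioned on $\Omega_1$. It is carried by $\Gamma$. Put
$$
H_k=\Big\{\sum_{i\le k}e^{L_i}U_i^6\le A\Big\},\qquad a_k=\E\big[Z_kU_k^6\,1_{H_k}\big].
$$
Then $\Omega_1\subset H_k$, and
\begin{equation}\label{ak}
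\sum_ke^{-\ell(k)}a_k\le A .
\end{equation}
Fix an integer $K$. As $m$ is bounded on $[0,K]$, the measure $P^0=Z_K^{-1}\nu$ is a probability on $\F_K$, under which $y$ is a Brownian motion on $[0,K]$. Hence $\nu^*$ has a density $M_K^*$ with respect to $\W$ on $\F_K$, and
\begin{equation}\label{dom}
M_K^*(y)\le C\,\E^0\big[Z_K1_{H_K}\ \big|\ y|_{[0,K]}\big],\qquad \int(M_K^*)^2\,d\W\le Ca_K .
\end{equation}

\begin{cor}\label{nocover}
There are no sets $A_k\in\F_k$ such that $\Gamma\subset\limsup A_k$ and $\sum e^{\ell(k)}\W(A_k)<\infty$.
\end{cor}

\begin{proof}
By (\ref{dom}), $\nu^*(A_k)\le C(a_k\W(A_k))^{1/2}$. This would be summable by (\ref{ak}) and the Cauchy--Schwarz inequality, which contradicts $\nu^*(\Gamma)=1$.
\end{proof}

\section{Adapted trigonometric chaos and $L^2$-theory}\label{sec:L2}

\begin{thm}\label{suff}
If a behavior $\Gamma$ is not $\beta$-negligible, then {\rm(c)} holds, and {\rm(a)} holds for the Gaussian series.
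\end{thm}

By Lemma \ref{frost}, we may apply \S3 with $\ell(v)=\kappa v$. The sum of $N^{-1-\beta}$ over $k-1<v_N\le k$ is at most $Ce^{-\kappa k}$. So (\ref{ak}) and (\ref{dom}) show that the law of $(x(v_N))_N$ under $\nu^*$ satisfies (c). The rest of this section proves (a).

\subsection{Definition of the $\T$-martingale}
We put
$$
Q_K(t)=M_K^*(\theta_tW).
$$
For each $t$ this is a non-negative martingale of mean $1$. By (\ref{dom}), it is dominated by an average of exponentials
$$
\exp\Big(\int_0^Km\cdot d(\theta_tW)-\frac12\int_0^K|m|^2\Big).
$$
For a constant $m=\alpha$ this is the Gaussian form of the chaos of \cite{FM}. Here $m$ reacts to the past of the series at the point $t$. We know nothing about how it depends on $t$, but its regularity in time is enough.

\subsection{Correlations}
The following truncated second moment estimate is of the kind used for Gaussian chaos in \cite{Be,La}.

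\begin{lem}\label{corr}
Let $t\ne t'$, and let $k\ge0$ be the least integer with $e^{-2k}\le|t-t'|$. Then
$$
\E\,Q_K(t)Q_K(t')\le
\begin{cases}
C\sum_{j\ge k}e^{-3(j-k)}a_j&\text{if }k\le K,\\
Ca_K&\text{if }k>K.
\end{cases}
$$
\end{lem}

\begin{proof}
The second bound follows from (\ref{dom}). Suppose $k\le K$.

Let $\Pi(y,dm)$ be the conditional law of $m$ given $y$ under $P^0$. Given $W$, choose $m$ and $m'$ independently with laws $\Pi(\theta_tW,\cdot)$ and $\Pi(\theta_{t'}W,\cdot)$. Under $P^0$, the process $y$ is a Brownian motion for a filtration to which $m$ is adapted. So the conditional law of $m|_{[0,v]}$ depends only on $y|_{[0,v]}$. Consequently $W$ is a Brownian motion for the filtration generated by $(W,m,m')$. This is the construction of Yamada and Watanabe \cite[Ch.~IX]{RY}.

The objects $Z,U,H$ are functions of the pair $(y,m)$, the integral in $Z$ being defined by parts. We evaluate them at $(\theta_tW,m)$, and write $Z',U',H'$ for their values at $(\theta_{t'}W,m')$. By (\ref{dom}),
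$$
\E\,Q_K(t)Q_K(t')\le C\,\E\big[Z_KZ_K'\,1_{H_K\cap H_K'}\big].
$$
We have $Z_jZ_j'=\mathcal E_j\exp(\Delta_1+\dots+\Delta_j)$, where $\mathcal E$ is a positive exponential martingale and
$$
\Delta_j=\re\int_{j-1}^j\overline{m_v}\,m_v'\,e^{i\lambda(v)(t-t')}\,dv .
$$
Abel summation of $\sum e^{in(t-t')}/n$ shows that the integral of $e^{i\lambda(v)(t-t')}$ over any subinterval of $[j-1,j]$ has modulus at most $Ce^{-2j}/|t-t'|$. The supremum plus the variation of $\bar mm'$ on $[j-1,j]$ is at most $3U_jU'_j$. Hence
$$
|\Delta_j|\le Ce^{-2(j-k)}U_jU_j' .
$$

Let $J$ be the last $j\in[k,K]$ with $U_jU'_j\ge e^{j-k}$. The index $j=k$ always qualifies. Then $\sum_{J<j\le K}|\Delta_j|\le C$, and $1_{\{J=j\}}\le e^{-3(j-k)}(U_jU_j')^3$. Therefore
$$
Z_KZ_K'1_{H_K\cap H_K'}\le C\sum_{j=k}^Ke^{-3(j-k)}\,Z_jZ_j'\,(U_jU_j')^3\,1_{H_j\cap H_j'}\ \frac{\mathcal E_K}{\mathcal E_j}.
$$
The last factor disappears on conditioning at time $j$. We conclude by the Cauchy--Schwarz inequality, since $\E^0[Z_j^2U_j^61_{H_j}]=a_j$.
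\end{proof}

\subsection{Energy and Peyri\`ere measure}\label{sec:pey}
Let $\mu_K=Q_K(t)\,dt/2\pi$. The integral of $|h|^{\beta-1}$ over $|h|\le e^{2-2k}$ is at most $Ce^{-\kappa k}$, and $\kappa<3$. Lemma \ref{corr} and (\ref{ak}) give
$$
\sup_K\ \E\iint\frac{d\mu_K(t)\,d\mu_K(t')}{|t-t'|^{1-\beta}}\le C\sum_je^{-\kappa j}a_j<\infty .
$$
In particular, for each continuous $\phi$ the martingale $\int\phi\,d\mu_K$ is bounded in $L^2$. So $\mu_K$ converges weakly a.s. to a measure $\mu$, and $\E\mu=dt/2\pi$. By lower semicontinuity and Fatou's lemma, $\mu$ has finite $(1-\beta)$-energy a.s.

Let $\phi(t,W)$ be bounded and measurable with respect to $t$ and $W|_{[0,K]}$. Then $\E\int\phi\,d\mu=\E\int\phi\,d\mu_K$. For the product of a continuous function of $t$ and a function of $W$ this follows from the convergence in $L^2$, and it extends by a monotone class argument. Thus, under the Peyri\`ere measure $\E\int\cdot\,d\mu$, the path $\theta_tW$ has law $\nu^*$. Since $\nu^*(\Gamma)=1$, the measure $\mu$ is a.s. carried by $E_\Gamma$. It is non-zero with positive probability, and the zero-one law completes the proof of Theorem \ref{suff}.

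\section{Negligible behaviors}

\begin{thm}\label{nec}
If a behavior $\Gamma$ is $\beta$-negligible, then $\capa_{1-\beta}E_\Gamma=0$ a.s. for the Gaussian series.
\end{thm}

A direct union bound is not available, because the sets in (\ref{negl}) may be sensitive to arbitrarily small changes of $t$. We shall erase the fine structure of the path at an exceptional point, and obtain a measure satisfying (\ref{weak}).

\subsection{Coding of paths}
Let $1\ge\epsilon_1\ge\epsilon_2\ge\cdots$ be positive and tend to $0$. For a locally $3/8$-H\"older path $x$, let $c_j$ be the point of $\epsilon_j\mathbb Z[i]$ nearest to $x(j)$, with $c_0=0$. Let $c_{j,n}$ be the point of $\epsilon_jn^{1/4}\mathbb Z[i]$ nearest to $g_{j,n}(x)$. Ties are broken by a fixed rule. The data with $j\le k$ form the \emph{word} of length $k$ of $x$. We identify a word $w$ with the set of paths which have it. It is a product of squares.

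Because positions are rounded rather than increments, the errors do not accumulate. By (K2), two paths with the same infinite word differ on $[j,j+1]$ by at most $C\epsilon_j$.

Also by (K2), $|g_{j,n}|\le Cu_jn^{1/8}$, so that $c_{j,n}=0$ for $n>(Cu_j/\epsilon_j)^8$. Thus there are countably many words of length $k$, and each has positive Wiener measure. We put
$$
s_j=1+|c_j-c_{j-1}|+\sum_nn|c_{j,n}|,\qquad r(w)=\max_{j\le k}e^{-(k-j)/10}s_j .
$$
Since $|c_{j,n}|\le2|g_{j,n}|$, we have $s_j\le C(u_j/\epsilon_j)^{18}$. Hence
\begin{equation}\label{rR}
r(w)\le C\epsilon_k^{-18}R_k(x)^{18}\qquad(x\in w).
\end{equation}

\begin{lem}\label{arc}
Let $w$ be a word of length $k$, and $\eta=\epsilon_k^5\,r(w)^{-2}$. For every arc $I$ of length $\eta e^{-2k}$,
$$
P(\theta_tW\in w\text{ for some }t\in I)\le C\,\W(w).
$$
\end{lem}

\begin{proof}
Let $x\in w$, $|h|\le\eta e^{-2k}$ and $j\le k$. By (K2), $[x]_{1/4,j}\le Cs_j$. The supremum and the variation of $e^{i\lambda(v)h}-1$ on $[j-1,j]$ are at most $C|h|e^{2j}$. Integration by parts gives
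$$[\theta_hx-x]_{1/4,j}\le C\eta e^{-2(k-j)}s_j .$$
So $\theta_h$ moves $x(j)$ by at most $\eta_j$, and $g_{j,n}$ by at most $\eta_jn^{1/4}$, where
$$
\eta_j=C\eta\,r(w)\,e^{-1.9(k-j)} .
$$
Thus $\theta_hx\in w^+$, the set obtained by dilating each square of index $j$ about its center by the factor $1+\tau_j$, with $\tau_j=2\eta_j/\epsilon_j$. Moving to a fixed point of $I$, we see that the probability in the lemma is at most $\W(w^+)$.

Consider a real interval with center $c$ and half-length $d$. Dilating it by $1+\tau$ multiplies its standard Gaussian measure by at most $(1+\tau)e^{\tau d|c|}$, by a change of variables. If $c=0$, the factor is at most $1+2\tau e^{-3d^2/8}$, by comparison with the middle half of the interval. For the Haar coefficients of index $j$ we have $d=\epsilon_jn^{1/4}/2$. At most $2s_j/\epsilon_j$ of their real centers are non-zero, and
$$
\sum d|c|\le s_j,\qquad \sum e^{-3d^2/8}\le C\epsilon_j^{-4}.
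$$
These coordinates therefore contribute a factor at most $\exp(C\tau_js_j\epsilon_j^{-4})$.

The positions have a joint density proportional to $\exp(-\frac12\sum|x(j)-x(j-1)|^2)$. Their dilation has Jacobian $\prod(1+\tau_j)^2$, and multiplies this density by at most $\exp(C\sum s_j\eta_j)$. Altogether,
$$
\log\frac{\W(w^+)}{\W(w)}\le C\epsilon_k^{-5}\sum_{j\le k}\eta_js_j\le C\epsilon_k^{-5}\eta\,r(w)^2=C.\qedhere
$$
\end{proof}

\subsection{Resampling within a word}

\begin{lem}\label{lift}
Let $\nu_0$ be a probability measure on locally $3/8$-H\"older paths, carried by a behavior $\Gamma$. There is a probability measure $\nu$ carried by $\Gamma$ such that
$$
\nu(A)\le e^2\sum_{w\text{ of length }k+1}\nu_0(w)\,\W(A\mid w)\qquad(A\in\F_k,\ k\ge1).
$$
\end{lem}

\begin{proof}
Let $\omega$ be the infinite word of a path with law $\nu_0$, and $\omega_n$ its prefix of length $n$. Given $\omega$, choose positions $y(1),\dots,y(n)$ according to $\W(\cdot\mid\omega_n)$, and put $y(j)=c_j$ for $j>n$.

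Fix $k<n$. For $z$ in the square of $c_k$, let $\pi_z$ be the law of $z+W(1)$ conditioned on the square of $c_{k+1}$. Both squares have diameter at most $\sqrt2$, and $d\pi_z/d\pi_{z'}(\zeta)$ is proportional to $e^{\zeta\cdot(z-z')}$. Hence $\pi_z\le e^2\pi_{z'}$. By the Markov property, the law of $(y(1),\dots,y(k))$ given $\omega$ has a density with respect to its law under $\W(\cdot\mid\omega_{k+1})$, of the form $\int\phi\,d\pi_{y(k)}$ with $\phi\ge0$. This density is therefore at most $e^2$.

The joint laws of $\omega$ and $(y(j))_j$ are tight. Take a weak limit point as $n\to\infty$. The bound just proved passes to the limit conditionally on $\omega_{k+1}$, and each $y(j)$ lies in the closure of its square. Now choose the Haar coefficients independently, with Gaussian laws conditioned on the squares prescribed by $\omega$. Let $\nu$ be the law of the resulting path $y$. It satisfies the inequality. Almost surely $\omega$ is the word of some $x\in\Gamma$, and then $y-x\to0$. So $y\in\Gamma$.
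\end{proof}

\subsection{Proof of Theorem \ref{nec}}
Group the sets in (\ref{negl}) according to $k=\lceil v_N\rceil$. We get $A_k\in\F_k$ with $\Gamma\subset\limsup A_k$ and $\sum e^{\kappa k}\W(A_k)<\infty$. Choose $\ell$ satisfying (\ref{gauge}), with $\ell(v)-\kappa v$ tending to infinity so slowly that
\begin{equation}\label{slow}
\sum_ke^{\ell(k)}\W(A_k)<\infty .
\end{equation}
Define the meshes by $\epsilon_{k+1}^{-41}=e^{\ell(k)-\kappa k}$ for $k\ge0$.

Suppose that $\capa_{1-\beta}E_\Gamma>0$ with positive probability. Restrict a measure of finite energy to a set where its potential is bounded. By (K4), on an event of positive probability we can select a probability measure $\mu$ on $E_\Gamma$ such that $\mu(I)\le C|I|^{1-\beta}$ for all arcs $I$, with $C$ deterministic. Condition on this event, choose $t$ with law $\mu$, and let $\nu_0$ be the law of $\theta_tW$.

For a word $w$ of length $k$, cover the circle with the arcs of Lemma \ref{arc}. This gives
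$$
\nu_0(w)\le C(\eta e^{-2k})^{-\beta}\,\W(w)\le Ce^{\kappa k}\epsilon_k^{-5}r(w)^2\,\W(w).
$$
Let $\nu$ be given by Lemma \ref{lift}. Using (\ref{rR}), we obtain for $A\in\F_k$
$$
\nu(A)\le Ce^{\kappa k}\epsilon_{k+1}^{-41}\int_AR_{k+1}^{36}\,d\W\le Ce^{\ell(k)}\int_AR_k^{36}\,d\W .
$$
In the last step we used $R_{k+1}\le R_k\,u_{k+1}$ and the independence of $u_{k+1}$ from $\F_k$. Thus $\nu$ satisfies (\ref{weak}), and Corollary \ref{nocover} contradicts (\ref{slow}). \qed

\section{Non-Gaussian coefficients}\label{sec:univ}

\subsection{An invariance principle}
We use Lindeberg's replacement method with a smoothed minimum, as in \cite{CCK}.

\begin{prop}\label{univ}
Let $\Gamma$ be a behavior and $F\subset\T$ a compact set. If the $\xi_n$ are real, assume that $F\subset(0,\pi)$ or $F\subset(\pi,2\pi)$. Then $P(E_\Gamma\cap F\ne\emptyset)$ is positive for the series {\rm(\ref{series})} if and only if it is positive for the Gaussian series.
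\end{prop}

\begin{proof}
Suppose that it is positive for one of the two series. By (K4) and inner regularity, there is a compact set $\mathcal K\subset\Gamma$ such that this series has $S(t)\in\mathcal K$ for some $t\in F$ with probability $p>0$. Put
$$
\|x\|_k=\max_{2^k<n\le2^{k+1}}|x_n-x_{2^k}|,\qquad D=\min_{t\in F,\ x\in\mathcal K}\ \sum_{k=k_0}^{k_1}\|S(t)-x\|_k .
$$
Let $\psi$ be smooth and decreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. We claim that exchanging the two laws in the block $N<n\le2N$, where $N=2^k$, changes $\E\psi(D)$ by at most $CN^{-1/16}\log N$, whatever the values in the other blocks.

Cut the block into $J=2^{\lfloor k/8\rfloor}$ equal parts. Take $N^3$ equally spaced points $\tau$ on the circle. Let $X(\tau)\in\CC^J$ list the values of $S_n(\tau)-S_N(\tau)$ at the ends of the parts. In $D$, replace $S_n(t)-S_N(t)$ by the entry of $X(\tau)$ for the part containing $n$, with $\tau$ nearest to $t$. The expected error is at most $C(\log N/J)^{1/2}$. Indeed, the change of point costs $CN^{-3/2}$, and what remains is a maximum of $N^4$ subgaussian sums of variance at most $1/J$.

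After this replacement, $D$ has the form $\min_\tau G_\tau(X(\tau))$, over the points $\tau$ which are used. Each $G_\tau$ is $1$-Lipschitz for the Euclidean norm, and depends only on the other blocks. Convolve $G_\tau$ with a Gaussian of standard deviation $1/J$ in each real coordinate. The result $\tilde G_\tau$ differs from $G_\tau$ by at most $CJ^{-1/2}$. Its derivatives of order $r=1,2,3$ in unit directions are at most $CJ^{r-1}$. Put
$$
\Phi=\psi\Big(-\frac1J\log\sum_\tau e^{-J\tilde G_\tau(X(\tau))}\Big).
$$
Then $\E|\Phi-\psi(D)|\le CJ^{-1/2}\log N$ for both laws.

A unit change of $\xi_n$ moves each $X(\tau)$ by at most $(J/N)^{1/2}$. Derivatives of the logarithm are expressed by averages over $\tau$ with weights of sum $1$. So the third derivatives of $\Phi$ in $\xi_n$ are at most $CJ^2(J/N)^{3/2}$. Replace the $N$ variables, one at a time, by Gaussians with the same covariance. By Taylor's formula, $\E\Phi$ changes by at most $CJ^{7/2}N^{-1/2}$. This proves the claim when $\E\xi_n^2=0$.

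In the real case we must still pass from real to complex Gaussians. The covariances of the real coordinates of the $X(\tau)$ then differ by $O(1/N)$. Indeed, the differences come from sums of $e^{in(\tau+\tau')}/n$ over intervals of the block, and $\tau+\tau'$ stays away from $2\pi\mathbb Z$ for large $k$. The second derivatives of $\Phi$ in these coordinates have absolute sum at most $CJ^3$. Gaussian interpolation bounds the change of $\E\Phi$ by $CJ^3/N$. The claim follows.

The errors are summable in $k$. So for large $k_0$, the other series satisfies $P(D\le1)\ge p/2$ for every $k_1$. As $D$ increases with $k_1$, compactness gives, with probability at least $p/2$, some $t\in F$ and $x\in\mathcal K$ with $\sum_{k\ge k_0}\|S(t)-x\|_k\le1$. Then $S(t)-x$ converges, and $t\in E_\Gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Theorem \ref{suff}, (b) implies (c). Conversely, assume (c). Since $\int M_N^2d\gamma$ increases with $N$, we have $\sum2^{-k\beta}\int M_{2^k}^2d\gamma<\infty$. Group the sets of any family (\ref{negl}) dyadically and argue as in Corollary \ref{nocover}. This gives (b).

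For the Gaussian series, the remaining assertions are Theorems \ref{suff} and \ref{nec}. They stay true if $0$ and $\pi$ are removed, because the measure $\mu$ of \S\ref{sec:pey} a.s. does not charge these points.

In general, apply Proposition \ref{univ} with $F=\T$ if $\beta=1$. If $\beta<1$, apply it to each realization of an independent copy of $F_{1-\beta}$, and use (K5) and Fubini's theorem. In the real case, intersect $F$ with countably many compact arcs exhausting $(0,\pi)$ and $(\pi,2\pi)$. We conclude by the zero-one law. \qed

\section{Applications to random trigonometric series}

\subsection{Comparison with the tree}
\begin{proof}[Proof of Theorem \ref{tree}]
Suppose that $\Gamma$ is $1$-negligible. The tree carries at most $2N$ different sequences $(x_1,\dots,x_N)$. By (\ref{negl}), a.s. only finitely many of the sets $A_N$ contain one of them. So no ray is in $\Gamma$.

Otherwise (c) holds with $\beta=1$. Multiply the uniform measure on rays by $M_{2^k}$, evaluated along the ray. For two rays which separate after depth $j$, the product of these densities has expectation $\int M_{2^{\min(j,k)}}^2d\gamma$. So the total mass is bounded in $L^2$. As in \S\ref{sec:pey}, the limit measure is carried by the rays in $\Gamma$, and the zero-one law applies. In both cases Theorem \ref{main} gives the same answer for the series.
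\end{proof}

\subsection{The endpoint $\alpha=2$}
\begin{proof}[Proof of Corollary \ref{edge}]
On the tree, consider $2(k\log2-\re x_{2^k})$. Its increments have variance $2\log2+O(2^{-k})$, and are a.s. $O(\sqrt k)$ uniformly over the vertices. Up to a sequence which converges along every ray, it is therefore the binary branching random walk $V_k$ with Gaussian steps of mean and variance $\sigma^2=2\log2$. This walk is in the boundary case.

(1) Let $a_c=\frac32(3\pi^2\sigma^2)^{1/3}$. Jaffuel \cite{Ja} proved that a ray with $V_k\le ak^{1/3}$ for all $k$ exists with positive probability if $a>a_c$, and with probability zero if $a<a_c$. In the second case the same holds for the barrier $ak^{1/3}+C$, since a shift of the first steps preserves null sets. In the first case, choose such a ray as a function of the walk. The Gaussian bridges along it, between the indices $2^k$ and $2^{k+1}$, are independent of the walk, and so are $O(\sqrt{\log k})$. Finally
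$$\tfrac12a_ck^{1/3}=\tfrac34(6\pi^2\log2^k)^{1/3}.$$
Apply Theorem \ref{tree} to the behaviors which bound the upper limit in (1) by a given rational number.

(2) Hu \cite{Hu} proved that, for $g$ increasing to infinity, the event
$$\min V_k<\tfrac12\log k-g(k)\quad\text{infinitely often}$$
has probability $0$ or $1$ according as $\sum k^{-1}e^{-g(k)}$ converges or diverges. If our series converges, the choice $g=2f-C$, for all $C$, excludes every ray. If it diverges, apply the test to the subtree of each vertex of depth $j$, with $g=2f(\cdot+j)+C$. For all $C$ and $k_0$, the rays with $V_k<\frac12\log k-2f(k)-C$ for some $k\ge k_0$ then form a dense open set. Baire's theorem gives a ray in all these sets. We conclude by Theorem \ref{tree}.
\end{proof}

\subsection*{}
\subsection{The series $\sum\rho_n\xi_ne^{int}$}

\begin{cor}\label{coef}
Suppose that $w_n=\sqrt n\rho_n$ is positive and monotone. If $w_n$ is bounded, let $\Gamma$ be a behavior. If $w_n\to\infty$, let $\Gamma$ be a Borel set invariant under adding sequences which are $o(w_N)$. Then Theorems \ref{main} and \ref{tree} hold for $\sum\rho_n\xi_ne^{int}$, with $\gamma$ the law of the partial sums of $\sum\rho_nz_n$.
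\end{cor}

\begin{proof}
The map $x\mapsto(\sum_{n\le N}w_n(x_n-x_{n-1}))_N$ is a linear bijection which respects the filtration. It sends (\ref{series}) to the new series. In the first case it preserves convergence, by Abel's test. In the second it sends convergent sequences to $o(w_N)$, by Kronecker's lemma. So the inverse image of $\Gamma$ is a behavior.
\end{proof}

For $\rho_n=n^{-r}$ with $r<\frac12$, this covers every Borel property of the normalized sums $N^{r-1/2}\sum_{n\le N}n^{-r}\xi_ne^{int}$ which is unaffected by errors tending to zero. We make no claim for irregular coefficients, or for the torus $\T^d$ with $d\ge2$.

\end{document}
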